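\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\O}{\mathcal{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}
\title{\Large\textbf{Finiteness of the Fundamental Group of Surfaces\\ of General Type with $\mathbf{K^2=3}$ and $\mathbf{p_g=0}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a minimal complex surface of general type with $p_g=0$ and $K^2\le 3$ has finite topological fundamental group. The bound $3$ is sharp. More generally, we show that a minimal surface of general type with generically large fundamental group satisfies $K^2\ge \frac{55}{18}\chi$. Residual finiteness is not assumed.
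\end{abstract}

\section{Introduction}
A minimal complex surface $S$ of general type with $p_g=0$ has $1\le K_S^2\le 9$. Its topological fundamental group is finite in the known examples with $K_S^2\le 3$, and it is infinite for the Keum--Naie surfaces, which have $K_S^2=4$ (cf.~\cite{BCP} and \cite{Na}). Bauer, Catanese and Pignatelli ask in \cite{BCP} for the largest integer $a$ such that $K_S^2\le a$ forces $\pi_1(S)$ to be finite.

The algebraic fundamental group is much better understood. It is finite when $K_S^2\le 2$ (cf.~\cite{Mi}, \cite{Re} and \cite{Be}). For $K_S^2=3$, Mendes Lopes and Pardini \cite{MP} proved that $S$ has no irregular finite \'etale cover. These results, like those of \cite{Xi} and \cite{Pa} on surfaces with $K^2<4\chi$, give information on $\pi_1(S)$ through its finite quotients. However, the fundamental group of a projective surface need not be residually finite \cite{To}. So they do not exclude an infinite group with few finite quotients.

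In this article we show that $a=3$. The main step concerns surfaces with generically large fundamental group, i.e., those whose universal cover has no compact curve through a very general point. We prove that such a surface satisfies $K^2\ge\frac{55}{18}\chi$. The constant is greater than the constant $3$ of Castelnuovo's inequality, and this strictness is what the case $K_S^2=3$ requires.

We use Atiyah's $L^2$ index theorem on the universal cover, as in \cite{Gr} and \cite{Ko}. When $\chi=1$, vanishing along a single orbit may already kill all square integrable canonical forms. We therefore impose base points of high multiplicity on a sparse invariant random set. If $K^2$ were close to $3\chi$, most local syzygies among three canonical forms with these base points would be global. We show that this contradicts a residue theorem, which plays the role of the Cayley--Bacharach relations (cf.~\cite[Chapter~5]{GH}).

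\section{Certain random spaces of holomorphic sections}
Let $S$ be a smooth minimal complex surface of general type, and write $K=K_S$ and $\chi=\chi(\O_S)\ge1$. Until the end of Section~4 we assume that $\Gamma=\pi_1(S)$ is infinite. Let $X$ be the universal cover and $F\subset X$ a relatively compact measurable fundamental domain. Fix a K\"ahler form $\kappa$ on $S$, with volume form $dv$. Line bundles on $S$ carry smooth Hermitian metrics, and we use the same symbols for pullbacks to $X$.

Denote by $H(L)$ the Hilbert space of square integrable holomorphic sections of $L$ on $X$. By the mean value inequality, its elements tend to zero at infinity. For a nonzero closed subspace $W\subset H(L)$ with orthonormal basis $(e_i)$, put $B_W=\sum|e_i|^2$. This function and its derivatives are bounded independently of $W$. On $\{B_W>0\}$ we have the semipositive form $\Theta_W=i\partial\bar\partial\log\sum e_j\bar e_j$, computed in any local frame.

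Let $\Gamma$ act on a standard probability space $\Omega$, preserving the measure. The word \emph{random} will always mean measurable and $\Gamma$-equivariant in $\omega\in\Omega$. Thus a random subspace of $H(L)$ is a measurable family of closed subspaces with $W_{\gamma\omega}=\gamma W_\omega$. Its dimension is
$$\dim W=\E\int_F B_W\,dv .$$
More generally, the dimension of a random subspace of $\ell^2(\Gamma)\otimes\mathcal H$, where $\mathcal H$ is a separable Hilbert space, is the expected trace of one diagonal block of its orthogonal projection. This is the von Neumann dimension over $L^\infty(\Omega)\rtimes\Gamma$ (cf.~\cite{Lu}, \cite{Ga} and \cite{AL}). We use the following standard properties, for spaces of finite dimension.
\begin{enumerate}
\item The dimension is additive on orthogonal sums and continuous along monotone sequences. It vanishes only if $W=0$ almost surely.
\item For a random bounded operator $T$ on $W$, we have $\dim W=\dim\ker T+\dim\overline{TW}$. We call the last term the \emph{rank} of $T$.
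\end{enumerate}

Dimensions do not change when $\Omega$ is enlarged by further random choices. In particular we may adjoin \emph{Gaussian sections} $g=\sum\xi_ie_i$ of $W$, where the $\xi_i$ are independent standard complex Gaussians. The series converges locally uniformly almost surely, and its law does not depend on the basis. Given $W$, the expectation of $|g|^2$ is $B_W$. In general $g$ is not square integrable.

A \emph{marking} is a random subset $Z$ of a fixed finite union of orbits. Its density is $d(Z)=\E\,\#(Z\cap F)$. Choose invariant local coordinates and frames at the points of these orbits, and write $(\O,\m)$ for the local ring at any of them. Put
$$J^k(Z)=\ell^2(Z)\otimes\O/\m^k,\qquad N_k=k(k+1)/2,$$
where the monomials are orthonormal. Then $\dim J^k(Z)=N_k\,d(Z)$. The jet map $W\to J^k(Z)$ is bounded, and we denote its kernel by $W(-kZ)$. We say that $kZ$ is \emph{independent} on $W$ if this map has dense image almost surely. In that case, property (2) has two consequences.
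\begin{enumerate}
\renewcommand{\labelenumi}{(\Roman{enumi})}
\item Given random subspaces $Q_z\subset(\O/\m^k)^n$ for $z\in Z$, the elements of $W^n$ whose jet at every $z$ lies in $Q_z$ form a subspace of codimension $\E\sum_{z\in Z\cap F}\operatorname{codim}Q_z$.
\item For $j<k$, the image of $W(-jZ)$ in $\ell^2(Z)\otimes\m^j/\m^k$ is dense. So $W(-jZ)$ maps onto $\m^j/\m^k$ at every $z\in Z$.
\end{enumerate}

From now on we write $V=H(K)$.

\begin{lemma}\label{le:dim}
$\dim V\ge\chi$ and $\dim H(2K)=\chi+K^2$.
\end{lemma}
\begin{proof}
Apply the $L^2$ index theorem \cite{At}. The second $L^2$ cohomology of $K$ is dual to $H(\O_X)$. This space is zero by the maximum principle, since $X$ is not compact. This gives the first assertion.

Since $K$ is semiample and big, it has a semipositive metric whose curvature is positive on a dense open set. By the Bochner--Kodaira identity on the complete manifold $X$, an $L^2$ harmonic $(2,i)$-form with values in $K$ vanishes on that set when $i>0$. So the higher reduced $L^2$ cohomology of $2K$ is zero.
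\end{proof}

For a positive measure $\mu$ on $X$, put $H(L)^\mu=\{s\in H(L):\int|s|^2d\mu<\infty\}$.

\begin{lemma}\label{le:weight}
Let $\mu$ be a random positive measure.
\begin{enumerate}
\item $H(L)^\mu$ contains random subspaces on which $\int|s|^2d\mu\le \mathrm{const}\cdot\|s\|^2$, and whose dimensions are arbitrarily close to $\dim\overline{H(L)^\mu}$.
\item If $\E\int_F B_{H(L)}\,d\mu<\infty$, then $H(L)^\mu$ is almost surely dense in $H(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The quadratic form $\int|s|^2d\mu$ is closed, by Fatou's lemma. Take the spectral subspaces for $[0,M]$ of the associated self-adjoint operator on $\overline{H(L)^\mu}$, and let $M\to\infty$.

(2) Let $k_p$ be the reproducing kernel of $H(L)$ at $p$. By invariance,
$$\int_F\E\int_X|k_p|^2d\mu\;dv(p)=\E\int_FB_{H(L)}\,d\mu<\infty .$$
So almost surely $k_p\in H(L)^\mu$ for almost all $p\in X$. These kernels span a dense subspace.
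\end{proof}

\begin{lemma}\label{le:dbar}
Let $W\subset H(L)$ be a closed subspace, and let $z$ be an isolated zero of $B_W$. Assume either that $M$ is an ample line bundle, or that $M$ is trivial and $\Theta_W>0$ on a punctured neighbourhood of $z$. Let $j$ be a germ of a section of $K+L+M$ at $z$, and let $\phi$ be a cutoff function with small support which equals $1$ near $z$. Then there is $f\in H(K+L+M)$ with
$$\int_X|f-\phi j|^2B_W^{-1}dv<\infty .$$
At a point where all elements of $W$ vanish to order at least $n\ge1$, the difference $f-\phi j$ vanishes to order at least $n-1$.
\end{lemma}
\begin{proof}
Remove from $X$ the preimage of an ample curve and the divisor of a nonzero element of $W$. The result is a Stein manifold. Divide the metric of $L$ by $B_W$, and give $M$ a positive, respectively flat, metric. The curvature of $L+M$ is then semipositive, and it is positive on the support of $\bar\partial\phi$. By H\"ormander's theorem in the form of \cite[VIII, Theorem~6.1]{De}, we can solve $\bar\partial u=\bar\partial(\phi j)$ with $\int|u|^2B_W^{-1}dv<\infty$. Since $B_W$ is bounded, $f=\phi j-u$ is square integrable, so it extends holomorphically to $X$. The last assertion follows from $B_W=O(|\zeta|^{2n})$ in local coordinates $\zeta\in\mathbb C^2$.
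\end{proof}

\section{Construction of multiple base points}
In this section and the next, we assume that a very general point of $X$ lies on no compact curve. Our aim is to construct independent base points of any given multiplicity which use up nearly all of $V$.

We start with $\Omega$ a product of countably many copies of $[0,1]^\Gamma$. The action on $\Omega$ is ergodic. For $p\in X$ and $0<\eta<1$, let $Z(p,\eta)$ be the set of points $\gamma p$ whose label in a new copy of $[0,1]^\Gamma$ is less than $\eta$. It has density $\eta$ and is independent of all earlier choices.

\begin{lemma}\label{le:thin}
Let $W\subset H(L)$ be a random subspace which almost surely maps onto $\O/\m^k$ at $p$. Then $W\to J^k(Z(p,\eta))$ has rank $N_k\eta-o(\eta)$ as $\eta\to0$.
\end{lemma}
\begin{proof}
Let $C$ be the orthogonal complement of the image of $W$ in $J^k(\Gamma p)$. Let $C_\eta\subset C$ consist of the vectors supported on $Z(p,\eta)\cup\{p\}$. The corank in question is $\eta$ times the expected trace at $p$ of the projection onto $C_\eta$. As $\eta\to0$, the spaces $C_\eta$ decrease to the space of vectors of $C$ supported at $p$, which is zero. We conclude by dominated convergence.
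\end{proof}

The next lemma is a familiar type of application of $L^2$ estimates on covers (cf.~\cite{NR} and \cite{Ta}).

\begin{lemma}\label{le:jets}
There is a line bundle $L$ on $S$ such that, for almost every $p\in X$ and every $k$, the space $H(L)$ maps onto $\O/\m^k$ at $p$.
\end{lemma}
\begin{proof}
By the usual $L^2$ estimate, there is an ample line bundle $A$ such that $H(A)$ has no base points. The invariant function $B_{H(A)}$ then has a positive lower bound. Let $p$ lie on no compact curve, and let $W\subset H(A)$ be the space of sections vanishing to order at least $k+1$ at $p$. On the zero set of $B_W$ we have $B_{H(A)}=B_{W^\perp}$. The latter function tends to zero at infinity, because $W^\perp$ is spanned by finitely many sections. So the zero set of $B_W$ is compact, and $p$ is isolated in it. By Lemma~\ref{le:dbar} we may take $L=K+2A$.
\end{proof}

\begin{proposition}\label{prop:jets}
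Let $W\subset V$ be a random subspace defined on $\Omega$, with $\dim W>0$. Then for almost every $p\in X$ and every $k$, almost surely $W$ maps onto $\O/\m^k$ at $p$.
\end{proposition}
\begin{proof}
The rank of $W\to\O/\m^k$ at a general point is almost surely constant, by ergodicity. By Fubini's theorem, for almost every $p$ these ranks are almost surely attained along $\Gamma p$. Fix such a point $p$ which also satisfies Lemma~\ref{le:jets}.

Suppose that the assertion fails. Then there is $r\ge1$ such that $W$ maps onto $\O/\m^r$ but not onto $\O/\m^{r+1}$. Near each $z\in\Gamma p$, the jets of order $r$ of $W$ form a proper holomorphic subbundle of the jet bundle. So $W$ satisfies a linear differential equation of order $r$ whose principal symbol $P$ at $z$ is nonzero. Hence $P(\partial)$ kills the initial form at $z$ of every element of $W$.

Choose linear coordinates $\zeta_1,\zeta_2$ such that $\partial_2^r$ occurs in $P(\partial)$. Then no nonzero form killed by $P(\partial)$ is divisible by $\zeta_2^r$. Let $R\ge2$ and $n=r(R-1)$. For forms $\varphi_1,\dots,\varphi_R$ of degree $n$, consider the maps
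\begin{equation}\label{eq:initial}
(q_1,\dots,q_R)\mapsto\sum\varphi_iq_i ,
\end{equation}
where the $q_i$ are forms of a common degree killed by $P(\partial)$. They are injective in every degree when $\varphi_i=\zeta_1^{r(R-i)}\zeta_2^{r(i-1)}$, since the nonzero summands have different orders in $\zeta_2$. So they are injective in every degree for almost all $(\varphi_i)$.

By Lemmas~\ref{le:thin} and \ref{le:jets}, we can choose $Z=Z(p,\eta)$ such that $H(L)\to J^{n+1}(Z)$ has corank less than $\eta$. Then $H(L)(-nZ)\to\ell^2(Z)\otimes\m^n/\m^{n+1}$ also has corank less than $\eta=d(Z)$. So with positive probability, and hence almost surely, there is $z\in Z$ at which $H(L)(-nZ)$ maps onto $\m^n/\m^{n+1}$.

Let $f_1,\dots,f_R$ be independent Gaussian sections of $H(L)(-nZ)$. Applying \eqref{eq:initial} to their initial forms at $z$, we see that $(s_i)\mapsto\sum f_is_i$ is almost surely injective on $W^R$. By Lemma~\ref{le:weight} with $\mu=\sum|f_i|^2dv$, this map is bounded into $H(K+L)$ on subspaces of arbitrarily small codimension. Thus $R\dim W\le\dim H(K+L)$ for all $R$, which is absurd.
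\end{proof}

We also need a theorem of Lyons \cite[Theorem~7.11]{Ly}. Let $C$ be a closed subspace of $\ell^2(I)$, with $I$ countable, and let $T\subset I$ be the determinantal process of the projection $P_C$. It contains $i$ with probability $\langle P_C\delta_i,\delta_i\rangle$. The theorem states that almost surely no nonzero vector of $C$ vanishes on $T$.

\begin{proposition}\label{prop:marking}
Let $k\ge1$. After enlarging $\Omega$, there are markings $Z$ such that $kZ$ is independent on $V$ and $N_k\,d(Z)$ is arbitrarily close to $\dim V$.
\end{proposition}
\begin{proof}
Fix a small $\e>0$. Call $(p,\eta)$ \emph{good} for $W$ if $W\to J^k(Z(p,\eta))$ has rank at least $(1-\e)N_k\eta$. By Proposition~\ref{prop:jets} and Lemma~\ref{le:thin}, every $W\subset V$ of positive dimension has good pairs, for almost every $p$.

Start with $W_0=V$. As long as $W_{n-1}\ne0$, choose a good pair $(p_n,\eta_n)$ for $W_{n-1}$, with $p_n$ in a new orbit and $\eta_n$ at least half of the supremum of its possible values. Put $W_n=W_{n-1}(-kZ(p_n,\eta_n))$. Then $\sum\eta_n<\infty$. If $\bigcap W_n$ had positive dimension, it would have a good pair $(p,\eta)$ in yet another orbit. This pair would be good for every $W_n$, so $\eta_n\ge\eta/2$ for all $n$, which is impossible. Hence $\dim W_n<\e$ for some $n$.

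Let $Z'=\bigcup_{i\le n}Z(p_i,\eta_i)$. Then $N_kd(Z')\ge\dim V-\e$, and the orthogonal complement $C$ of the image of $V$ in $J^k(Z')$ has dimension at most $\e N_kd(Z')$. Sample the determinantal process of $C$, whose index set consists of the pairs (point, monomial). Remove from $Z'$ every point which occurs in it, and call the remaining marking $Z$. Then $d(Z)\ge(1-\e N_k)d(Z')$. By Lyons' theorem no nonzero vector of $C$ is supported on $Z$, so $kZ$ is independent on $V$.
\end{proof}

\section{The bicanonical sections}
\begin{theorem}\label{thm:inequality}
Assume that a very general point of $X$ lies on no compact curve. Then $\dim H(2K)\ge\frac{73}{18}\dim V$. In particular, $K^2\ge\frac{55}{18}\chi$.
\end{theorem}

We first fix the data used in the proof. Let $m$ be a positive multiple of $6$, and let $Z$ be a marking of density $d>0$ such that $(m+2)Z$ is independent on $V$. Put $W=V(-mZ)$ and $B=B_W$. By (II), $W$ maps onto $\m^m/\m^{m+2}$ at every $z\in Z$. So $B$ is comparable to $|\zeta|^{2m}$ near $z$. Moreover $W$ defines an immersion of the blowup of $z$ along the exceptional curve, so $\Theta_W>0$ on a punctured neighbourhood of $z$.

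Take independent Gaussian sections $g_1,\dots,g_{m+1}$ of $W$ and $x_1,x_2,x_3$ of $V$. Write $g=(g_1,g_2,g_3)$ and $x=(x_1,x_2,x_3)$. The following hold almost surely.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\item At every $z\in Z$ we have
$$(g_1,\dots,g_{m+1})=\m^m,\qquad (g_1,g_2)\supset\m^{2m-1},\qquad \ell\big(\O/(g_1,\dots,g_4)\big)\le\tfrac23m^2 .$$
Indeed, the initial forms of the $g_i$ are general forms of degree $m$. For the last inequality, specialize four of them to the monomials $\zeta_1^{im/3}\zeta_2^{m-im/3}$, $0\le i\le3$.
\item Locally on $X$, the function $|g|^2$ is comparable to $B$, and $|x|^2$ is comparable to $B_V$.

Indeed, resolve the base ideal over a relatively compact open set. The moving parts of three Gaussian sections form a nondegenerate Gaussian field of complex rank $3$ on a surface. Almost surely such a field has no zero.
\end{enumerate}

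For $z\in Z$, put
$$Q_z=\{t\in(\O/\m^m)^3: g_1t_1+g_2t_2+g_3t_3\in\m^{2m}\}.$$
Define $\lambda_z\colon Q_z\to(\O/\m^m)^*$ by the Grothendieck residue
$$\lambda_z(t)(s)=\operatorname{Res}_z\frac{g_4\,t_3\,s\;d\zeta_1\wedge d\zeta_2}{g_1\,g_2}.$$
It is well defined by (A).

\begin{lemma}\label{le:local}
The rank of $\lambda_z$ is at least $m^2/12$.
\end{lemma}
\begin{proof}
The residue pairing on $\Lambda=\O/(g_1,g_2)$ is perfect (cf.~\cite[Chapter~5]{GH}). So the annihilator of an ideal $I\subset\Lambda$ has length $\ell(\Lambda/I)$. As $t$ runs through $Q_z$, the class of $g_4t_3$ runs through $g_4\operatorname{Ann}(g_3)$. Hence
$$\operatorname{rank}\lambda_z=\ell\big(\O/(g_1,g_2,g_3)\big)-\ell\big(\O/(g_1,\dots,g_4)\big).$$
Counting modulo $\m^{3m/2}$, the first length is at least $N_{3m/2}-3N_{m/2}=\frac34m^2$. The second is at most $\frac23m^2$ by (A).
\end{proof}

Let $\rho=\min(1,\operatorname{dist}(\cdot,Z))$, and let $g\wedge dg$ be the triple of Wronskians $g_i\,dg_j-g_j\,dg_i$. We introduce three random measures:
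\begin{gather*}
\mu_1=\frac{\rho^{2m}}{B^{1/2}|g|}\,dv,\qquad
\mu_2=\frac{B^{1/2}|g_4|^2\,|g\wedge dg|^2}{|x|^2\,|g|^7}\,dv,\\
\mu=\mu_2+|x|^2dv+\sum_{i=1}^{m+1}|g_i|^2(dv+\mu_1).
\end{gather*}
Let $\A$ be the closure of $H(2K)^{\mu_1}$ in $H(2K)$.

\begin{lemma}\label{le:integrable}
\begin{enumerate}
\item $V^\mu$ is almost surely dense in $V$.
\item $(m-1)Z$ is independent on $\A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{le:weight}, it suffices to show that $\E\int_FB_V\,d\mu<\infty$. We first integrate over the Gaussian sections, with $W$ fixed. At a point where $B>0$, the vector $g/B^{1/2}$ is a standard Gaussian in $\mathbb C^3$. So the inverse of its norm has finite moments of all orders less than $6$. It follows that all terms of $\mu$ other than $\mu_2$ have bounded expected density.

For $\mu_2$, note that $|x|^2\mu_2$ is unchanged if all sections of $W$ are multiplied by the same holomorphic unit. So we may assume that the orthonormal basis of $W$ satisfies $\sum e_i\bar e_i=1$ and $\sum\bar e_i\,de_i=0$ at the point. Then $g$, $dg$, $g_4$ and $x$ are independent there, and $\E|dg|^2$ is a constant multiple of the trace of $\Theta_W$. The density of $\mu_2$ is at most $|x|^{-2}|g_4|^2|g|^{-5}|dg|^2$. Thus the conditional expectation of $B_V\mu_2$ is at most a constant times $\Theta_W\wedge\kappa$.

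It remains to bound this form. Choose $C>0$ such that the curvature of the metric of $K$ is at most $C\kappa$. For $\delta>0$, on $\{B>0\}$ we have
$$i\partial\bar\partial\log(B+\delta)\ge\frac{B}{B+\delta}\,\Theta_W-C\kappa .$$
The expectation of $\log(B+\delta)$ is a smooth invariant function, so it descends to $S$. Take expectations, wedge with $\kappa$, integrate over $S$ and let $\delta\to0$. We obtain $\E\int_F\Theta_W\wedge\kappa\le C\int_S\kappa^2$.

(2) Let $z\in Z$ and let $j$ be a monomial. Lemma~\ref{le:dbar}, with $M$ trivial, gives $f\in H(2K)$ with $\int|f|^2\rho^{2m}B^{-1}dv<\infty$. Modulo $\m^{m-1}$, the jet of $f$ is $j$ at $z$ and zero at the other points of $Z$. We choose these countably many sections before the Gaussian sections. Since $B^{1/2}/|g|$ has constant finite conditional expectation, they lie in $H(2K)^{\mu_1}$ almost surely.
\end{proof}

\begin{lemma}\label{le:residue}
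The following holds almost surely. Let $t\in(V^{\mu_2})^3$ satisfy $g_1t_1+g_2t_2+g_3t_3=0$, and let $s\in V$ satisfy $x_is\in H(2K)^{\mu_1}$ for $i=1,2,3$. If the series $\sum_{z\in Z}\lambda_z(t)(s)$ converges absolutely, then its sum is zero.
\end{lemma}
\begin{proof}
On $\{g\neq0\}$, define in a local frame
$$\theta=\frac{\det(\bar g,d\bar g,t)}{(g\cdot\bar g)^2},\qquad \Psi=g_4\,s\wedge\theta .$$
Here $\theta$ is a $(0,1)$-form with values in $-K$, so $\Psi$ is a scalar $(2,1)$-form. We check three properties of $\Psi$.
\begin{enumerate}
\item \emph{$\Psi$ is closed, and its integral over a small sphere around $z\in Z$ is $c\,\lambda_z(t)(s)$ for a universal constant $c\ne0$.}

Locally on $\{g\ne0\}$ we can write $t=g\times h$ with $h$ holomorphic. Lagrange's identity gives $\theta=\bar\partial\big((\bar g\cdot h)/(g\cdot\bar g)\big)$, so $\Psi$ is closed. On $\{g_i\ne0\}$ choose the solution $h^{(i)}$ whose $i$-th entry is zero. Then
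$$h^{(1)}-h^{(2)}=\frac{t_3}{g_1g_2}\,g .$$
So on a punctured neighbourhood of $z$, the form $\theta$ represents the \v Cech cocycle $\pm t_3/(g_1g_2)$. The assertion is now the Dolbeault description of the residue (cf.~\cite[Chapter~5]{GH}).

\item \emph{$\Psi$ is closed as a current on $X\setminus Z$.}

This is a local question. Blow up so that locally $g=\sigma g'$, where $\sigma$ is holomorphic and $g'$ has no zero. By (B), $|\sigma|$ is comparable to $B^{1/2}$, so $g_4/\sigma$ is holomorphic. Also $|t|=O(B_V^{1/2})=O(|x|)$. The hypothesis on $s$ therefore shows that the meromorphic $2$-forms $t_is/\sigma$ are locally square integrable. Hence they are holomorphic on the blowup. Thus
$$\Psi=\frac{g_4}{\sigma}\cdot\frac{s\wedge\det(\bar g',d\bar g',t)}{\sigma\,(g'\cdot\bar g')^2}$$
extends to a smooth closed form on the blowup.

\item \emph{$\rho^m\Psi$ is integrable on $X$.}

We have $|\Psi|\le\mathrm{const}\cdot|s||t||g_4||g\wedge dg||g|^{-4}$. By the Cauchy--Schwarz inequality,
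$$\Big(\int\rho^m|\Psi|\,dv\Big)^2\le\mathrm{const}\cdot\int|x|^2|s|^2d\mu_1\int|t|^2d\mu_2<\infty .$$
\end{enumerate}
Choose a smooth $\phi_0\ge0$ with compact support and $\sum_\gamma\gamma\phi_0=1$, which is constant near each point of the orbits containing $Z$. Let $\phi_n$ be the partial sums over an exhaustion of $\Gamma$ by finite sets. The forms $d\phi_n$ are uniformly bounded. They vanish on a uniform neighbourhood of $Z$, and they vanish on any given compact set for large $n$. By (1), (2) and Stokes' theorem,
$$c\sum_{z\in Z}\phi_n(z)\lambda_z(t)(s)=\pm\int_Xd\phi_n\wedge\Psi .$$
By (3), the right-hand side tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Let $\e>0$. By Lemmas~\ref{le:weight} and \ref{le:integrable}~(1), there is a random subspace $V_0\subset V^\mu$ of codimension at most $\e$ in $V$, on which $\int|s|^2d\mu$ is a bounded form. So multiplication by each $g_i$ and each $x_i$ is bounded from $V_0$ to $H(2K)$, and $g_iV_0\subset\A$. There is also a random subspace $\A_0\subset H(2K)^{\mu_1}$ of codimension at most $\e$ in $\A$. Put
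$$Y=\overline{g_1V_0+\dots+g_{m+1}V_0},\qquad b_1=\dim Y(-2mZ),\qquad b_2=\dim H(2K)-\dim\A .$$
Below, the constants in $O(\e)$ depend only on $m$.

First we bound $b_1+b_2$ from above. By (A), the $g_i$ define a surjection $(\O/\m^m)^{m+1}\to\m^m/\m^{2m}$ at each point of $Z$. By (I), the composite $V_0^{m+1}\to Y\to J^{2m}(Z)$ therefore has rank at least $(N_{2m}-N_m)d-O(\e)$. Hence
$$\dim Y\ge b_1+(N_{2m}-N_m)d-O(\e).$$
Since $Y\subset\A(-(m-1)Z)$, Lemma~\ref{le:integrable}~(2) gives $\dim\A\ge\dim Y+N_{m-1}d$. As $N_{2m}-N_m+N_{m-1}=2m^2$, we get
\begin{equation}\label{eq:upper}
\dim H(2K)\ge2m^2d+b_1+b_2-O(\e).
\end{equation}

Next we bound $b_1+3b_2$ from below. Choose $M$ such that the points $z\in Z$ with $\|\lambda_z\|>M$ have density at most $\e$. Let $T\subset V_0^3$ consist of the triples whose jet modulo $\m^m$ is zero at these points and lies in $Q_z$ at the other points of $Z$. The $\lambda_z$ define a bounded operator $\lambda\colon T\to J^m(Z)^*$. Apply (I) to the local conditions defining $T$ and $\ker\lambda$. By Lemma~\ref{le:local}, the rank of $\lambda$ is at least $m^2d/12-O(\e)$.

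The map $t\mapsto g_1t_1+g_2t_2+g_3t_3$ sends $T$ into $Y(-2mZ)$. So its kernel $T_0$ has codimension at most $b_1$ in $T$, and
$$\operatorname{rank}\lambda|_{T_0}\ge m^2d/12-b_1-O(\e).$$
On the other hand, the space
$$V_1=\{s\in V_0: x_1s,\ x_2s,\ x_3s\in\A_0\}$$
has codimension at most $3b_2+O(\e)$ in $V$. Since $mZ$ is independent on $V$, the annihilator in $J^m(Z)^*$ of the jets of $V_1$ has dimension at most $3b_2+O(\e)$. For $t\in T_0$ and $s\in V_1$, the series $\sum\lambda_z(t)(s)$ pairs two square summable sequences. So Lemma~\ref{le:residue} shows that $\lambda(T_0)$ lies in this annihilator. Hence
\begin{equation}\label{eq:lower}
b_1+3b_2\ge m^2d/12-O(\e).
\end{equation}

Combining \eqref{eq:upper} and \eqref{eq:lower} and letting $\e\to0$, we obtain $\dim H(2K)\ge\frac{73}{36}m^2d$. By Proposition~\ref{prop:marking}, we may take $d$ arbitrarily close to $\dim V/N_{m+2}$. Letting $m\to\infty$ gives $\dim H(2K)\ge\frac{73}{18}\dim V$. The last assertion follows from Lemma~\ref{le:dim}.
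\end{proof}

\section{The fundamental group}
We now drop the assumptions on $\pi_1(S)$. By Campana \cite{Ca} and Koll\'ar \cite{Ko}, there is a dominant rational map $f\colon S\dashrightarrow\Sigma$ with connected fibres and the following properties. It restricts to a proper morphism between dense open subsets. An irreducible subvariety through a very general point lies in a fibre of $f$ if and only if the fundamental group of its normalization has finite image in $\pi_1(S)$.

\begin{proposition}\label{prop:alternative}
Let $S$ be a minimal surface of general type with $K^2<\frac{55}{18}\chi$ and infinite fundamental group. Then $S$ has a fibration over a curve such that the fundamental group of a general fibre has finite image in $\pi_1(S)$. Moreover, $S$ has an irregular finite \'etale cover.
\end{proposition}
\begin{proof}
Since $\pi_1(S)$ is infinite, $\Sigma$ is not a point. An irreducible compact curve in $X$ has finite stabilizer in $\pi_1(S)$. So the normalization of its image in $S$ has fundamental group with finite image in $\pi_1(S)$. If $\Sigma$ were a surface, a very general point of $X$ would therefore lie on no compact curve, contrary to Theorem~\ref{thm:inequality}.

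Hence $\Sigma$ is a curve, which we take to be smooth. The general fibres of $f$ are disjoint, so $f$ is a morphism. For a general fibre $\Phi$ there is an exact sequence
$$\pi_1(\Phi)\to\pi_1(S)\to\pi_1^{orb}(\Sigma)\to1,$$
where the orbifold structure records the multiple fibres. The first map has finite image, so $\pi_1^{orb}(\Sigma)$ is infinite. It therefore contains the fundamental group of a curve of positive genus as a subgroup of finite index. The corresponding \'etale cover of $S$ is irregular.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ be a minimal complex surface of general type with $p_g(S)=0$ and $K_S^2\le3$. Then $\pi_1(S)$ is finite.
\end{theorem}
\begin{proof}
We have $q(S)=0$, $\chi=1$ and $K^2<\frac{55}{18}$. By Proposition~\ref{prop:alternative}, it suffices to know that $S$ has no irregular finite \'etale cover. For $K^2=3$ this is proved in \cite{MP}. For $K^2\le2$ it holds because the algebraic fundamental group is finite (cf.~\cite{Mi}, \cite{Re} and \cite{Be}).
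\end{proof}

\section{Remarks on related questions}
Theorem~\ref{thm:main} shows that the topological and algebraic fundamental groups coincide when $p_g=0$ and $K^2\le3$. So the known restrictions on the algebraic group apply to the topological one. The Keum--Naie surfaces show that the theorem does not extend to $K^2=4$. The companion question of \cite{BCP}, whether $K^2\ge7$ forces $\pi_1(S)$ to be infinite, is not addressed here.

Proposition~\ref{prop:alternative} also applies when $p_g>0$. It is shown in \cite{MP} that a minimal surface of general type with $q=0$ and $K^2\le3\chi$ has an irregular finite \'etale cover if and only if it has a base point free pencil of hyperelliptic curves of genus $3$ with at least four double fibres. It follows that all other surfaces with these invariants have finite topological fundamental group.

Finally, Reid conjectured that the fundamental group of a minimal surface of general type with $K^2<4\chi$ is finite or commensurable with that of a curve (cf.~\cite{Re} and \cite[p.~294]{BHPV}). This predicts that the constant $\frac{55}{18}$ in Theorem~\ref{thm:inequality} can be replaced by $4$. Our argument does not reach that value.

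\end{document}
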